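\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{adefinition}[theorem]{Definition}
\newenvironment{definition}{\begin{adefinition}\rm}{\end{adefinition}}
\newtheorem{aremark}[theorem]{Remark}
\newenvironment{remark}{\begin{aremark}\rm}{\end{aremark}}
\numberwithin{equation}{section} \numberwithin{theorem}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{On the Optimal Rate of Convergence and the Bulk Universality for the sum of rank one matrices with log-concave distribution}
\author{Claude}
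\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sum of a non-random $n\times n$ real symmetric or hermitian matrix $H_n^{(0)}$ and of $m$ rank-one matrices, determined by independent isotropic log-concave vectors and real amplitudes $\tau_\alpha$. Pajor and Pastur proved that its empirical eigenvalue measure obeys the Marchenko--Pastur law. We show that the error in this law, in the Kolmogorov distance, is at most $C\log n/n$ with high probability. The constant is absolute, nothing is assumed about $m$, $H_n^{(0)}$ or the amplitudes, and the order is optimal in this generality. We also prove that the local eigenvalue statistics at a fixed energy of the bulk are those of the GOE or the GUE. No symmetry of the law of the vectors is required.
\end{abstract}

\section{Introduction: Problem and Main Results}

Consider the $n\times n$ random matrix
\begin{equation}\label{H}
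H_{n,m}=H_n^{(0)}+\sum_{\alpha=1}^m\tau_\alpha L_{Y_\alpha},\qquad L_Yx=(x,Y)Y .
\end{equation}
Here $n\ge2$, the $Y_\alpha$ are independent random vectors of $\mathbb R^n$ (the case $\beta=1$) or of $\mathbb C^n$ (the case $\beta=2$), the $\tau_\alpha$ are real numbers, and $H_n^{(0)}$ is a non-random real symmetric or hermitian matrix respectively. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $H_{n,m}$, and let
\begin{equation}
N_{n,m}(\Delta)=\mathrm{Card}\{j:\lambda_j\in\Delta\}/n
\end{equation}
be their Normalized Counting Measure. Its non-random counterpart is the unique probability measure $\nu_{n,m}$ whose Stieltjes transform $f(z)=\int(\lambda-z)^{-1}\nu_{n,m}(d\lambda)$ satisfies
\begin{equation}\label{MPE}
f(z)=\frac1n\Tr\Big(H_n^{(0)}-z+\frac1n\sum_{\alpha=1}^m\frac{\tau_\alpha}{1+\tau_\alpha f(z)}\Big)^{-1},\qquad \Im z\ne0 .
\end{equation}
This is the Marchenko--Pastur equation written for the given $n$, $m$, $H_n^{(0)}$ and $\tau_\alpha$. For the existence and uniqueness of $\nu_{n,m}$ see \cite{MP,SB,PP}.

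Suppose that $m/n\to c<\infty$, that the eigenvalue distribution of $H_n^{(0)}$ has a weak limit, and that the amplitudes are an i.i.d. sample, independent of the vectors. Then $N_{n,m}$ and $\nu_{n,m}$ have the same non-random limit. This was proved in \cite{MP} for vectors uniform on the sphere, and by Pajor and Pastur \cite{PP} for all isotropic log-concave vectors. It was later extended to vectors whose quadratic forms obey a law of large numbers \cite{BZ,Ya}.

The finer results known for log-concave vectors concern sample covariance matrices, i.e., $H_n^{(0)}=0$, $\tau_\alpha=1$ and $m$ proportional to $n$. Bao and Xu \cite{BX}, building on \cite{PY}, proved the rigidity of eigenvalues for $c\neq1$, which gives the rate $n^{-1+\varepsilon}$ for every $\varepsilon>0$. Local laws with the same loss $n^\varepsilon$, for a general covariance and in regular parts of the spectrum, are due to Fan, Ma, Paquette and Wang \cite{FMPW} and to Ma and Misiakiewicz \cite{MM}. The Tracy--Widom law at the edge was obtained in \cite{BX} for unconditional vectors, and by Chen and Lyu \cite{CL} in general. For vectors with independent components one also knows rates $n^{-1}\log^Cn$ \cite{GT} and bulk universality \cite{ESYY,PY}. The exact order $\log n/n$ is known for unitary invariant ensembles \cite{CFLW,LY} and for Wigner matrices \cite{BLZ}.

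We obtain two results for the general model (\ref{H}) with isotropic log-concave vectors. The first (Theorem \ref{t:rate}) is the inequality
\begin{equation}\label{intro1}
\PP\Big\{\sup_\Delta|N_{n,m}(\Delta)-\nu_{n,m}(\Delta)|>\frac{C(\log n+t)}{n}\Big\}\le e^{-t},\qquad t\ge0,
\end{equation}
where $\Delta$ runs over all intervals and $C$ is an absolute constant. It holds for all $n$, $m$, $H_n^{(0)}$ and $\tau_\alpha$, so that atoms, hard edges and cusps of $\nu_{n,m}$ are allowed. The order $\log n/n$ cannot be lowered (Remark \ref{r:sharp}).

The second (Theorem \ref{t:bulk}) describes the spectrum on the scale $1/n$. If $E$ is a point of the bulk and $\rho$ is the density of $\nu_{n,m}$ at $E$, then all correlation functions of the points $n\rho(\lambda_j-E)$ converge to the bulk correlation functions of the GOE ($\beta=1$) or the GUE ($\beta=2$). There is no averaging over $E$. To our knowledge this is new even for $H_n^{(0)}=0$, $\tau_\alpha=1$ and vectors uniform on a general convex body.

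We use the following terminology. For a matrix $A$, $\|A\|$ is the operator norm, $\|A\|_2$ is the Hilbert--Schmidt norm, $|A|=(A^*A)^{1/2}$, and $\av A=n^{-1}\Tr A$.

\begin{definition}[Isotropic and log-concave vectors]
A vector $Y\in\mathbb R^n$ is isotropic if $\E Y=0$ and $\E L_Y=n^{-1}$. It is log-concave if it has a density $e^{-U}$ with $U:\mathbb R^n\to(-\infty,\infty]$ convex. A vector $Y\in\mathbb C^n$ has these properties if $(\Re Y,\Im Y)\in\mathbb R^{2n}$ has them.
\end{definition}

\begin{definition}[Variance condition]
Let $\kappa\ge1$. A vector $Y$ satisfies $(V_\kappa)$ if $\E L_Y=n^{-1}$ and, for every complex matrix $A$,
\[
\E|(AY,Y)-\av A|^2\le\kappa n^{-2}\|A\|_2^2 .
\]
\end{definition}

\begin{remark}
The proof of (\ref{intro1}) uses only $(V_\kappa)$. Thus it also covers vectors $n^{-1/2}(x_1,\dots,x_n)$ with independent centered components of unit variance and bounded fourth moments.
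\end{remark}

Section 2 collects the tools. In Section 3 we prove (\ref{intro1}) by adding the rank-one terms one at a time, while moving the spectral parameter along a characteristic of (\ref{MPE}). Successive addition goes back to \cite{MP} (see also \cite{SV}), and characteristics were used for local laws in continuous time in \cite{HL,SW,MM}. The point here is that the resulting discrete process has bounded jumps, whose drift and variance are controlled by $(V_\kappa)$ alone. In Section 4 we derive approximate loop equations on the scale $1/n$ and deduce universality from the theorem of Landon, Sosoe and Yau \cite{LSY}. The use of microscopic loop equations for this purpose comes from the work on regular graphs surveyed in \cite{HY} and from \cite{BH}. In \cite{Poly} it is combined with the equidistribution of eigenvectors. Our task is to obtain these equations when the components of the vectors are dependent.

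\section{Spectral and Probabilistic Tools}

In Sections 2 and 3 the letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. We use the principal branches of $\arg$ and $\log$.

\begin{lemma}\label{l:res}
Let $A$ be hermitian, $\tau\in\mathbb R$, $\eta=\Im z>0$, $G=(A-z)^{-1}$, $\widetilde G=(A+\tau L_Y-z)^{-1}$ and $d=(1+\tau(GY,Y))^{-1}$. Then $\|G\|\le1/\eta$, $G^*G=\Im G/\eta$,
\begin{equation}\label{rank1}
\widetilde G=G-\tau d\,GL_YG,\qquad \widetilde GY=d\,GY,\qquad \Tr|\widetilde G-G|\le1/\eta ,
\end{equation}
\begin{equation}\label{argid}
\Im\Tr\log(A+\tau L_Y-z)-\Im\Tr\log(A-z)=\arg(1+\tau(GY,Y)).
\end{equation}
\end{lemma}

These facts are standard. The bound in (\ref{rank1}) follows from $|1/d|\ge|\tau|\eta|GY|^2$. Formula (\ref{argid}) follows from the determinant of a rank-one perturbation and continuity in $\tau$. The next lemma is a form of Pleijel's inversion formula.

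\begin{lemma}\label{l:smooth}
Let $\mu$ be a probability measure with Stieltjes transform $s$, and let $z=E+i\eta$, $\eta>0$. Then
\[
\pi\mu((-\infty,E])=-\int\arg(\lambda-z)\mu(d\lambda)-\eta\Re s(z)+O(\eta\Im s(z)).
\]
\end{lemma}

\begin{proof}
Put $x=(\lambda-E)/\eta$, so that $-\arg(\lambda-z)=\mathrm{arccot}\,x\in(0,\pi)$. The function $\pi\mathbf 1_{x\le0}-\mathrm{arccot}\,x+x/(1+x^2)$ is bounded and is $O(|x|^{-3})$ at infinity. Hence it is $O(1/(1+x^2))$, and it remains to integrate.
\end{proof}

\begin{lemma}\label{l:mart}
Let $X_1,\dots,X_m$ be real random variables adapted to a filtration. Suppose that, given the past, the mean and the variance of $X_k$ are at most a non-random $\sigma_k$, and that $X_k$ exceeds its conditional mean by at most $2\pi$. Then
\[
\PP\Big\{\max_k\sum_{j\le k}X_j\ge u\Big\}\le\exp\Big(C\sum_k\sigma_k-u\Big).
\]
\end{lemma}

\begin{proof}
Since $e^x\le1+x+Cx^2$ for $x\le2\pi$, the process $\exp\sum_{j\le k}(X_j-C'\sigma_j)$ is a supermartingale for a suitable $C'$. Apply the maximal inequality.
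\end{proof}

Let $P_n$ be the least constant such that
\begin{equation}\label{poinc}
\Var\{\varphi(X)\}\le P_n\,\E|\nabla\varphi(X)|^2,\qquad X=\sqrt n\,Y,
\end{equation}
for all smooth $\varphi$ and all isotropic log-concave $Y$ of $\mathbb R^n$ or $\mathbb C^n$. Part (i) below is due to Klartag \cite{Kl}. Part (ii) is the Kannan--Lov\'asz--Simonovits conjecture, proved in the recent preprints \cite{BKL,BK}. For quadratic $\varphi$, the only case in which we use (ii), it was proved earlier by Letwin \cite{Le}.

\begin{theorem}\label{t:KLS}
(i) $P_n\le C\log n$. (ii) $P_n\le C$.
\end{theorem}

Applying (\ref{poinc}) to $(AX,X)$, we see that isotropic log-concave vectors satisfy $(V_\kappa)$ with $\kappa=CP_n$. For a log-concave law, the $L^p$ norm of a polynomial of degree at most two is at most $C_p$ times its $L^2$ norm \cite{CW}. Hence for all $p\ge2$
\begin{equation}\label{mom}
\E^{1/p}|(AY,Y)-\av A|^p\le C_p\frac{\sqrt{P_n}\|A\|_2}{n},\qquad \E^{1/p}|(Y,x)|^p\le C_p\frac{|x|}{\sqrt n}.
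\end{equation}

The following substitute for Gaussian integration by parts is in the spirit of the higher order Stein kernels of \cite{Fa}. We write $\mathrm{div}\,V=\sum_a\partial V_a/\partial x_a$, with Wirtinger derivatives if $\beta=2$.

\begin{lemma}\label{l:stein}
Let $Y$ be isotropic and log-concave, $X=\sqrt nY$, and let $V$ be a smooth $\mathbb C^n$-valued function whose derivatives grow at most polynomially. Then
\[
|\E\{(V(X),X)-\mathrm{div}\,V(X)\}|\le P_n\sqrt n\;\E^{1/2}\|\nabla^2V(X)\|_2^2 ,
\]
where $\|\nabla^2V\|_2^2$ is the sum of the squared moduli of all real second derivatives of all components of $V$.
\end{lemma}

\begin{proof}
By isotropy the left side vanishes if $V$ is affine over $\mathbb R$. We may therefore assume that $\E V=0$ and $\E\nabla V=0$. Then the left side is at most $\sqrt n\,\E^{1/2}|V|^2$. Now apply (\ref{poinc}) twice.
\end{proof}

Finally, let $W$ be the GOE or GUE matrix with $\E|W_{jk}|^2=1/n$ for $j\ne k$. Denote by $\mathcal R_{\beta,k}$ its limiting $k$-point correlation function in the bulk, normalized to density one. For instance $\mathcal R_{2,k}=\det\{\sin\pi(x_j-x_l)/\pi(x_j-x_l)\}$. We say that a sequence of point processes $\{x_j\}$ \emph{has the sine limit} if for all $k$ and $\varphi\in C_c(\mathbb R^k)$
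\begin{equation}\label{sine}
\E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}\varphi(x_{j_1},\dots,x_{j_k})\to\int_{\mathbb R^k}\varphi\,\mathcal R_{\beta,k}\,dx .
\end{equation}
We need a special case of \cite[Theorem 2.2]{LSY}. That theorem is written out for $\beta=1$, and is stated there to hold for $\beta=2$ with notational changes.

\begin{theorem}\label{t:LSY}
Fix $0<\varepsilon<1/4$ and $c_1,C_1>0$. Let $A=A_n$ be non-random, real symmetric or hermitian, and $s(z)=\av{(A-z)^{-1}}$. Suppose that $\|A-E\|\le n^{C_1}$ and
\[
c_1\le\Im s(x+i\eta)\le C_1\quad\text{for}\quad|x-E|\le n^{-1/4},\quad n^{-1+\varepsilon/2}\le\eta\le10 .
\]
Let $t=n^{-1+\varepsilon}$, and let $s_t(z)$ be the unique solution of $s_t=s(z+ts_t)$ in the upper half-plane. If $|E'-E|\le n^{-1/4}/2$ and $\rho'=\pi^{-1}\Im s_t(E'+i0)$, then $\{n\rho'(\lambda_j(A+\sqrt tW)-E')\}$ has the sine limit.
\end{theorem}

\section{Proof of the Rate of Convergence}

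In this section the $Y_\alpha$ are independent and satisfy $(V_\kappa)$, and we write $\nu=\nu_{n,m}$. We first introduce the characteristic. Fix $z$ with $\eta=\Im z>0$, put $f=f(z)$, $v=\Im f$, $K=n\eta v$, and define
\[
\theta_k=\frac{\tau_k}{1+\tau_kf},\qquad z_k=z-\frac1n\sum_{\alpha>k}\theta_\alpha,\qquad \eta_k=\Im z_k,\qquad K_k=n\eta_kv,
\]
\[
b_k=v|\theta_k|\le1,\qquad s_k=b_k^2/K_k .
\]
Since $\Im\theta_k=-v|\theta_k|^2$, we have $K_{k-1}=K_k+b_k^2=(1+s_k)K_k$ and $K_m=K$. Equation (\ref{MPE}) reads $f=\av{(H_n^{(0)}-z_0)^{-1}}$, so $v\le1/\eta_0$, that is, $K_0\le n$. If $K\ge1$, then $s_k\le1$, and therefore
\begin{equation}\label{sums}
\sum_ks_k\le2\log\frac{K_0}K\le2\log n,\qquad \sum_k\frac{s_k}{K_k}\le2\sum_k\Big(\frac1{K_k}-\frac1{K_{k-1}}\Big)\le\frac2K .
\end{equation}
These bounds do not involve $m$, $H_n^{(0)}$ or the amplitudes. Set
\[
H_k=H_n^{(0)}+\sum_{\alpha\le k}\tau_\alpha L_{Y_\alpha},\qquad R_k=(H_k-z_k)^{-1},\qquad D_k=n\eta_k(\av{R_k}-f).
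\]
Then $D_0=0$, and $R_m$ is the resolvent of $H_{n,m}$ at $z$.

\begin{proposition}\label{p:flow}
There is an absolute constant $C_0$ with the following property. If $u\ge C_0\kappa\log n$ and $K\ge C_0u$, then with probability at least $1-3e^{-u/2}$
\[
\max_k|D_k|\le u\qquad\text{and}\qquad n\Big|\int\arg(\lambda-z)\,(N_{n,m}-\nu)(d\lambda)\Big|\le u .
\]
\end{proposition}

\begin{proof}
Let $T$ be the first $k$ with $|D_k|>u$, and put $\sigma_k=s_k(\kappa+u^2/K_k)$. By (\ref{sums}),
\begin{equation}\label{sumsig}
\sum_k\sigma_k\le4u/C_0 .
\end{equation}
We examine step $k$ on the event $T\ge k$. Let $\E_k$ and $\Var_k$ refer to $Y=Y_k$ only. Drop the index $k$ from $\tau,\theta,b,s,\sigma$, and write
\[
D=D_{k-1},\qquad R=R_{k-1},\qquad Q=(H_{k-1}-z_k)^{-1}.
\]
We repeatedly use the identities $|\theta|/n\eta_k=b/K_k$ and $|\theta|^2v/n\eta_k=s$. We have
\begin{equation}\label{QR}
Q=R+n^{-1}\theta QR,\qquad \|R\|,\|Q\|\le1/\eta_k,\qquad \av R-f=vD/K_{k-1}.
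\end{equation}
Since $\av{R^*R}=\Im\av R/\eta_{k-1}$, $|D|\le u$ and $\|\theta Q/n\|\le1/K_k$, it follows that
\begin{equation}\label{ward}
\av{R^*R},\ \av{Q^*Q}\le(1+Cu/K_k)\,v/\eta_k\le Cv/\eta_k .
\end{equation}
Introduce
\[
w=\theta((QY,Y)-f),\qquad p=\eta_k\theta(Q^2Y,Y),\qquad \xi=\frac p{1+w}.
\]
Then $1+\tau(QY,Y)=(1+\tau f)(1+w)$. By (\ref{rank1}), $\xi=\eta_k\Tr(Q-R_k)$ and $|\xi|\le1$. From $(V_\kappa)$, (\ref{QR}) and (\ref{ward}) we get
\begin{equation}\label{wp}
\begin{gathered}
\E_kw=\theta vD/K_{k-1}+O(s),\qquad |\E_kp|\le b(1+Cu/K_k),\\
\Var_kw+\Var_kp\le C\kappa s,\qquad \E_k|w|^2\le C\sigma .
\end{gathered}
\end{equation}
The exact identities $\xi=p-\xi w=p-pw+\xi w^2$ and the bound $|\xi|\le1$ now give
\begin{equation}\label{xi}
\E_k\xi=\E_kp-\E_kp\,\E_kw+O(\sigma),\qquad \Var_k\xi\le C\sigma .
\end{equation}
No higher moments of $Y$, and no lower bound on $|1+w|$, are needed here.

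By (\ref{QR}) and (\ref{ward}),
\[
D_k=\frac D{1+s}+\eta_k\theta\av{QR}-\xi,\qquad \eta_k\theta\av{QR}=\eta_k\theta\av{Q^2}+O(s)=\E_kp+O(s).
\]
Combining this with (\ref{wp}) and (\ref{xi}), we find
\[
\E_kD_k=D\Big(\frac1{1+s}+\frac{\theta v\,\E_kp}{K_{k-1}}\Big)+O(\sigma).
\]
Since $b^2/K_{k-1}=s/(1+s)$, the bracket has modulus at most $1+Csu/K_k$. Thus
\[
|\E_kD_k|\le|D|+C\sigma,\qquad \Var_kD_k\le C\sigma .
\]
The function $\phi(x)=(1+|x|^2)^{1/2}$ on $\mathbb C$ is $1$-Lipschitz and its Hessian is bounded by $1$. Hence $\E_k\phi(D_k)\le\phi(D)+C\sigma$ and $\Var_k\phi(D_k)\le C\sigma$. Also $|\phi(D_k)-\E_k\phi(D_k)|\le2$, because $|\xi|\le1$. Apply Lemma \ref{l:mart} to $(\phi(D_k)-\phi(D_{k-1}))\mathbf 1_{T\ge k}$. By (\ref{sumsig}), for large $C_0$,
\[
\PP\{T\le m\}\le\exp(1-u+Cu/C_0)\le e^{-u/2}.
\]

We turn to the second assertion. Let $\Theta_k=\Im\Tr\log(H_k-z_k)$. By (\ref{argid}),
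\[
\Theta_k-\Theta_{k-1}=\arg(1+\tau(QY,Y))+\Im\Tr\log(1-n^{-1}\theta R).
\]
The first term equals $\arg(1+\tau f)+\arg(1+w)$, since $\arg(1+\tau(QY,Y))$ and $\arg(1+\tau f)$ both lie in $[0,\pi)$ or both in $(-\pi,0]$. On $T\ge k$ the second term equals
\[
-\Im(\theta\av R)+O(s)=-\Im(\theta f)-\Im\E_kw+O(s).
\]
Consequently
\[
Z_k:=\Theta_k-\Theta_{k-1}-\arg(1+\tau f)+\Im(\theta f)=\arg(1+w)-\Im\E_kw+O(s),
\]
where the error does not depend on $Y$. For all $w\ne-1$ we have $|\arg(1+w)-\Im w|\le C|w|^2$ and $|\arg(1+w)|\le\min(\pi,C|w|)$. So $|\E_kZ_k|$ and $\Var_kZ_k$ are at most $C\sigma$, and $|Z_k-\E_kZ_k|\le2\pi$. Lemma \ref{l:mart}, applied to $\pm Z_k\mathbf 1_{T\ge k}$, gives
\[
\PP\Big\{T>m,\ \Big|\sum_kZ_k\Big|>u\Big\}\le2e^{-u/2}.
\]
To identify $\sum_k Z_k$, consider the function of $z$
\[
\Tr\log(H_n^{(0)}-z_0)+\sum_k\big(\log(1+\tau_kf)-\theta_kf\big).
\]
Its derivative is $-nfz_0'-f\sum_k\theta_k'=-nf$, and its imaginary part tends to $-n\pi/2$ as $z\to i\infty$. Hence its imaginary part is $n\int\arg(\lambda-z)\nu(d\lambda)$. This shows that $\sum_kZ_k=n\int\arg(\lambda-z)(N_{n,m}-\nu)(d\lambda)$.
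\end{proof}

This leads to our first main result.

\begin{theorem}\label{t:rate}
Let $n\ge2$ and $m\ge1$. Let $H_n^{(0)}$ be any real symmetric or hermitian matrix, let $\tau_1,\dots,\tau_m$ be any real numbers, and let $Y_1,\dots,Y_m$ be independent vectors satisfying $(V_\kappa)$. Then for all $t\ge0$
\begin{equation}\label{rate}
\PP\Big\{\sup_\Delta|N_{n,m}(\Delta)-\nu_{n,m}(\Delta)|>\frac{C(\kappa\log n+t)}n\Big\}\le e^{-t},
\end{equation}
where the supremum is over all intervals and $C$ is an absolute constant. In particular (\ref{intro1}) holds for independent isotropic log-concave vectors.
\end{theorem}

\begin{proof}
Put $u=C_0\kappa\log n+2\log(6n)+2t$. We may assume $C_0u<n$, since otherwise (\ref{rate}) is trivial. Let $F_N$ and $F$ be the distribution functions of $N_{n,m}$ and $\nu$.

If $E$ is not an atom of $\nu$, then $\eta\Im f(E+i\eta)$ increases continuously from $0$ to $1$ as $\eta$ runs over $(0,\infty)$. Choose $\eta$ so that $K=C_0u$. Proposition \ref{p:flow} and Lemma \ref{l:smooth}, applied to both measures, give
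\[
\PP\{n|F_N(E)-F(E)|>Cu\}\le3e^{-u/2}.
\]
Non-atoms are dense. By Fatou's lemma the same bound therefore holds at every $E$, and also for the left limits $F_N(E-0)-F(E-0)$.

Use both bounds at the points $\inf\{E:F(E)\ge j/n\}$, $1\le j<n$. By monotonicity, $n\sup|F_N-F|\le Cu+1$ outside an event of probability $6ne^{-u/2}\le e^{-t}$. This proves (\ref{rate}). The last assertion follows from Theorem \ref{t:KLS}(ii).
\end{proof}

\begin{remark}\label{r:sharp}
The factor $\log n$ in (\ref{intro1}) cannot be replaced by $o(\log n)$. Take complex Gaussian vectors, $\tau_\alpha=\sqrt{n/m}$ and $H_n^{(0)}=-\sqrt{m/n}$, and let $m\to\infty$ with $n$ fixed. Then $H_{n,m}$ converges in law to the GUE, and $\nu_{n,m}$ converges to the semicircle law. For the GUE, $n\sup|F_N-F|/\log n\to1/\pi$ in probability \cite{CFLW}. See \cite{LY} for the Laguerre ensemble.
\end{remark}

\begin{remark}
Random amplitudes independent of the vectors are handled by conditioning. In the setting of \cite{PP}, Theorem \ref{t:rate} and the Borel--Cantelli lemma show that almost surely the log-concave and the Gaussian ensembles are within $O(\log n/n)$ of each other. So the limit theorem of \cite{PP} follows from its Gaussian case. No rate with respect to the limit itself is possible in general, since $m/n$ and the spectrum of $H_n^{(0)}$ may converge arbitrarily slowly.
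\end{remark}

\section{Proof of the Bulk Universality}

Fix $\delta\in(0,1)$. Throughout this section we assume:

\begin{itemize}
\item[(A)] The $Y_\alpha$ are independent, isotropic and log-concave, and $m\le n/\delta$. The numbers $\|H_n^{(0)}\|$ and $|\tau_\alpha|$ are at most $n^{1/\delta}$. The set $I=\{\alpha:\delta\le|\tau_\alpha|\le1/\delta\}$ has at least $\delta n$ elements.
\item[(B)] At the point $E=E_n$ the limit $f_*=f(E+i0)$ exists, $\Im f_*\ge\delta$ and $|f_*|\le1/\delta$.
\end{itemize}

Constants may now depend on $\delta$ and on the number $k$ of spectral parameters, but constants in exponents never depend on $\varepsilon$. We use only part (i) of Theorem \ref{t:KLS}, so that $\kappa\le C\log n$.

We write $\xi\prec\Psi$ or $\xi=O_\prec(\Psi)$ if $\PP\{|\xi|>n^{a}\Psi\}\le n^{-D}$ for all $a,D>0$ and all large $n$, uniformly in the parameters. The variables whose expectations we take are bounded by $n^C(1+\max|Y_\alpha|)^C$. For non-random $\Psi\ge n^{-C}$, the relation $\xi\prec\Psi$ is therefore equivalent to the same bound for all $L^p$ norms, and it passes to conditional expectations and Cauchy integrals.

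Put $H=H_{n,m}$, $G(z)=(H-z)^{-1}$, $g=\av G$, and
\[
G_\alpha=G|_{Y_\alpha=0},\qquad d_\alpha=(1+\tau_\alpha(G_\alpha Y_\alpha,Y_\alpha))^{-1},\qquad q_\alpha=(GY_\alpha,Y_\alpha).
\]
By (\ref{rank1}), $\tau_\alpha q_\alpha=1-d_\alpha$. Integration by parts gives
\begin{equation}\label{gf}
|g(z)-f(z)|\le\pi|\Im z|^{-1}\sup|F_N-F| .
\end{equation}

\begin{lemma}\label{l:reg}
There are $r,c>0$ such that for $\Im z>0$ and $|z-E|\le4r$
\[
|f(z)-f_*|\le C|z-E|,\qquad \Im f(z)\ge\delta/2,\qquad \Im z_0\ge c .
\]
If a non-random hermitian matrix of norm at most $n^{-1/3}$ is added to $H_n^{(0)}$, then for large $n$ conditions (A) and (B) hold with $\delta/2$, and $f_*$ changes by $O(n^{-1/9})$.
\end{lemma}

\begin{proof}
Suppose that $v=\Im f(z)>\delta/4$ and $|f(z)|<4/\delta$. Then $\eta_0\ge vn^{-1}\sum_\alpha|\theta_\alpha|^2\ge c$. Let $a_j$ be the eigenvalues of $R_0$. Differentiating (\ref{MPE}), we get
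\[
f'\cdot\Big(1-n^{-2}\sum_{j,\alpha}(a_j\theta_\alpha)^2\Big)=\av{R_0^2}.
\]
Since $v=\eta_0\av{R_0^*R_0}$, we have $n^{-2}\sum|a_j\theta_\alpha|^2\le1$. So the real part of the bracket is at least
\[
\frac2{n^2}\sum_{j,\alpha}(\Im(a_j\theta_\alpha))^2\ge\frac2n\sum_\alpha(\Im(f\theta_\alpha))^2=\frac2n\sum_\alpha\frac{\tau_\alpha^2v^2}{|1+\tau_\alpha f|^4}\ge c .
\]
Thus $|f'(z)|\le C$. By continuity, $f$ is $C$-Lipschitz in a half-plane neighbourhood of fixed radius of any point where $|f-f_*|\le\delta/10$. This proves the first assertion.

At $\zeta=E+in^{-1/9}$ the perturbation changes $g$ by at most $n^{-1/3}(\Im\zeta)^{-2}=n^{-1/9}$. By (\ref{gf}) and Theorem \ref{t:rate}, applied to both matrices, it changes $f(\zeta)$ by $O(n^{-1/9})$. The Lipschitz bound around $\zeta$ for the perturbed $f$ gives the second assertion.
\end{proof}

We record some consequences. The density of $\nu$ on $[E-2r,E+2r]$ is bounded above and below. By Theorem \ref{t:rate}, simultaneously for all subintervals $\Delta$ of this interval,
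\begin{equation}\label{count}
nN_{n,m}(\Delta)\prec1+n|\Delta| .
\end{equation}
By interlacing the same holds with one vector removed.

Fix an arbitrary $\varepsilon_0>0$. For $|z-E|\le r$ and $\eta=\Im z\ge n^{-1+\varepsilon_0}$, write $M=n\eta$. Then (\ref{gf}) and Lemma \ref{l:res} give
\begin{equation}\label{loc}
g-f\prec M^{-1},\qquad \av{G_\alpha}-f\prec M^{-1},\qquad \|G_\alpha\|_2\prec nM^{-1/2}.
\end{equation}
By (\ref{mom}), $(G_\alpha Y_\alpha,Y_\alpha)-f\prec M^{-1/2}$, and the mean of this difference in $Y_\alpha$ is $O_\prec(M^{-1})$. Let $\alpha\in I$ and $e_\alpha(z)=(1+\tau_\alpha f(z))^{-1}$, so that $|e_\alpha|\le C$. Taylor's formula yields, for $\zeta_1,\zeta_2\in\{z,\bar z\}$,
\begin{equation}\label{dal}
\begin{gathered}
d_\alpha=e_\alpha+O_\prec(M^{-1/2}),\qquad \E_\alpha d_\alpha=e_\alpha+O_\prec(M^{-1}),\\
\E_\alpha\{d_\alpha(\zeta_1)d_\alpha(\zeta_2)\}=e_\alpha(\zeta_1)e_\alpha(\zeta_2)+O_\prec(M^{-1}).
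\end{gathered}
\end{equation}
Finally, $|Y_\alpha|\prec1$ by (\ref{mom}). The matrix Chernoff inequality \cite{Tr}, applied to the vectors truncated at $|Y_\alpha|\le n^a$, gives $\|\sum_\alpha L_{Y_\alpha}\|\prec1$.

We now pass to the microscopic domain
\[
\mathcal M_\varepsilon=\{z:|z-E|\le n^{-1+\varepsilon},\ |\Im z|\ge n^{-1-\varepsilon}\},\qquad 0<\varepsilon<1/60 .
\]
For $z\in\mathcal M_\varepsilon$ and real $\lambda$,
\begin{equation}\label{comp}
|\lambda-E-i/n|\le|\lambda-E-in^{-1+\varepsilon}|\le3n^{2\varepsilon}|\lambda-z| .
\end{equation}

\begin{proposition}\label{p:iso}
Let $z\in\mathcal M_\varepsilon$ and $\alpha\in I$, and let $x,y$ be non-random unit vectors. Each of the quantities
\[
\av{|G(z)|},\quad\av{|G_\alpha(z)|},\quad(G_\alpha(z)x,y),\quad n^{-1}(G_\alpha^2(z)x,y),\quad d_\alpha(z)
\]
is $O_\prec(n^{3\varepsilon})$.
\end{proposition}

\begin{proof}
The first two bounds follow from (\ref{count}) and (\ref{comp}). For the last one let $z'=E+in^{-1+\varepsilon}$. The function $q_\alpha$ is the Stieltjes transform of a positive measure, so (\ref{comp}) gives $|q_\alpha(z)-q_\alpha(z')|\le6n^{2\varepsilon}\Im q_\alpha(z')$. By (\ref{dal}), $q_\alpha(z')\prec1$.

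For the remaining two bounds it suffices to show that
\begin{equation}\label{deloc}
\Im(G_\alpha(E+i\eta)x,x)\prec1,\qquad n^{-1+\varepsilon_0}\le\eta\le r,
\end{equation}
for every $\varepsilon_0>0$. Indeed, summation over dyadic $\eta$ then gives $(|G_\alpha(E+i/n)|x,x)\prec1$, and we conclude by (\ref{comp}) and the Schwarz inequality. (For $H_n^{(0)}=0$ and $\tau_\alpha=1$, estimates of this kind are in \cite{MM}.)

Reorder the vectors so that $\alpha=m$. Use the notation of Proposition \ref{p:flow} at the point $E+i\eta$, with $u=K^{1/2}$. Let $A_k=(R_kx,x)$. By Lemma \ref{l:reg}, $|A_0|\le C_1$. Let $T'$ be the first $k$ with $|D_k|>u$ or $|A_k|>2C_1$. On $T'\ge k$ we have
\begin{equation}\label{Qx}
|Rx|^2=\Im A_{k-1}/\eta_{k-1}\le C/\eta_k,\qquad |Qx|^2=|Q^*x|^2\le C/\eta_k ,
\end{equation}
and
\[
A_k-A_{k-1}=\frac\theta n(QRx,x)-\frac{h_k}{1+w},\qquad h_k=\theta(Qx,Y)(QY,x).
\]
By (\ref{QR}) and (\ref{Qx}) the first term is $\E_kh_k+O(b^2/K_k^2)$. By (\ref{mom}) and (\ref{wp}), $\E_k^{1/p}|h_k|^p\le C_pb/K_k$ and $w\prec bK_k^{-1/2}$. Thus
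\[
A_k-A_{k-1}=-(h_k-\E_kh_k)+O_\prec(s_kK^{-1/2}).
\]
Burkholder's inequality and (\ref{sums}) show that $\max_{k\le\min(T',m)}|A_k-A_0|\prec K^{-1/2}$. Together with Proposition \ref{p:flow}, this gives $T'>m$ with probability at least $1-n^{-D}$, for every $D$. Since $Q=G_m(E+i\eta)$ at step $k=m$, (\ref{Qx}) implies (\ref{deloc}).
\end{proof}

Let $\omega_\alpha$, $\alpha\in I$, be real numbers with $|\omega_\alpha|\le\delta^{-2}$. Define
\begin{equation}\label{Sga}
S=\sum_{\alpha\in I}\omega_\alpha L_{Y_\alpha},\quad \gamma=\frac1n\sum_{\alpha\in I}\frac{\omega_\alpha}{|1+\tau_\alpha f_*|^2},\quad a=\frac1n\sum_{\alpha\in I}\frac{\omega_\alpha\tau_\alpha|f_*|^2}{|1+\tau_\alpha f_*|^2},
\end{equation}
and $B=S-\gamma$. Then $\|B\|\prec1$. Since $\av{SG}=n^{-1}\sum\omega_\alpha q_\alpha$, Lemma \ref{l:reg}, (\ref{loc}) and (\ref{dal}) give
\begin{equation}\label{BG}
\av{BG(z)}=a+O_\prec(M^{-1/2}),\qquad \E\av{BG(z)}=a+O_\prec(M^{-1})
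\end{equation}
for $|z-E|\le n^{-1/2}$ and $M=n\Im z\ge n^{\varepsilon_0}$.

The next proposition says that $(Su_j,u_j)$ is close to $\gamma$ for each eigenvector $u_j$ of $H$ with eigenvalue near $E$. As in \cite{CES}, we estimate a trace that contains two resolvents.

\begin{proposition}\label{p:que}
Let $\{u_j\}$ be an orthonormal eigenbasis of $H$, and let
\[
\Xi=\sum_j\frac{|(Bu_j,u_j)|}{1+n^2(\lambda_j-E)^2}.
\]
Then $\E\,\Xi\prec n^{-1/40}$.
\end{proposition}

\begin{proof}
Put $\eta=n^{-4/5}$, $M=n\eta$ and $\ell=n^{-3/4}$. Let $z=x+i\eta$ with $|x-E|\le\ell$, and
\[
\mathcal T(x)=\eta^2\,\Tr(B\,\Im G(z)\,B\,\Im G(z)).
\]
For $\zeta_1,\zeta_2\in\{z,\bar z\}$ let $Z=G(\zeta_1)BG(\zeta_2)$. Let $Z_\alpha$ and $B_\alpha$ denote $Z$ and $B$ at $Y_\alpha=0$, where $\alpha\in I$. We claim that
\begin{equation}\label{Z}
\|Z_\alpha\|_2\prec\frac{1+\mathcal T^{1/2}}{\eta^2},\qquad \Tr Z\prec\frac{M^{1/2}}{\eta^2},\qquad \Tr(Z-Z_\alpha)\prec\frac{M^{-1/2}}{\eta^2}.
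\end{equation}
The first bound holds because $\|Z\|_2^2=\mathcal T/\eta^4$, while $\|Z-Z_\alpha\|_2\prec\eta^{-2}$ by (\ref{rank1}).

Let $\psi=\Tr BG$ and $\psi_\alpha=\Tr B_\alpha G_\alpha$. The trace $\Tr Z$ is one of $\psi'(z)$, $\overline{\psi'(z)}$ and $\Im\psi(z)/\eta$, and likewise for $Z_\alpha$. Since $a$ is real, (\ref{BG}) and Cauchy's formula give the second bound. Next,
\[
\psi-\psi_\alpha=\omega_\alpha q_\alpha-\tau_\alpha d_\alpha(G_\alpha B_\alpha G_\alpha Y_\alpha,Y_\alpha).
\]
This is $O_\prec(1/\eta)$ by (\ref{rank1}), so $\psi_\alpha'\prec nM^{-1/2}/\eta$ as well. By (\ref{mom}) and (\ref{loc}), the last quadratic form is $\psi_\alpha'/n+O_\prec(M^{-1/2}/\eta)$. Hence in fact $\psi-\psi_\alpha\prec M^{-1/2}/\eta$. All this holds in the disc of radius $\eta/2$ around $z$, and the third bound follows.

By (\ref{rank1}),
\[
(ZY_\alpha,Y_\alpha)=d_\alpha(\zeta_1)d_\alpha(\zeta_2)(Z_\alpha Y_\alpha,Y_\alpha)+\omega_\alpha q_\alpha(\zeta_1)q_\alpha(\zeta_2).
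\]
The last term is $O_\prec(1)$. By (\ref{dal}) and $(V_\kappa)$, the mean in $Y_\alpha$ of the first term is
\[
\big(e_\alpha(\zeta_1)e_\alpha(\zeta_2)+O_\prec(M^{-1})\big)\av{Z_\alpha}+O_\prec(M^{-1/2})\,n^{-1}\|Z_\alpha\|_2 .
\]
Here $f(z)$ may be replaced by $f_*$, since $\ell\le M^{-1}$. Multiply by $\omega_\alpha$, sum over $I$, and use (\ref{Z}) and $n\le M^{-1/2}\eta^{-2}$. We obtain
\[
\E\,\Tr BZ=(\tilde\gamma-\gamma)\,\E\,\Tr Z+O_\prec\big(M^{-1/2}\eta^{-2}(1+\E^{1/2}\mathcal T)\big).
\]
If $\zeta_1\ne\zeta_2$, then $\tilde\gamma=\gamma$. If $\zeta_1=\zeta_2=z$, then $\tilde\gamma=\gamma'$, where $\gamma'=n^{-1}\sum\omega_\alpha(1+\tau_\alpha f_*)^{-2}$. Since $2\mathcal T=\eta^2(\Tr BGBG^*-\Re\Tr BGBG)$, this gives
\begin{equation}\label{ET}
\E\mathcal T(x)=-\tfrac12\eta^2\,\Re\big\{(\gamma'-\gamma)\,\E\psi'(x+i\eta)\big\}+O_\prec\big(M^{-1/2}(1+\E^{1/2}\mathcal T(x))\big).
\end{equation}
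By the second relation in (\ref{BG}), $\E\psi'(\zeta)\prec(\Im\zeta)^{-2}$ for $\Im\zeta\ge\eta$ and $|\zeta-E|\le2\ell$. Hence $\E\mathcal T\prec1$, and the error in (\ref{ET}) is $O_\prec(M^{-1/2})$.

The first term in (\ref{ET}) is analytic, and we reduce it by averaging. Integrate (\ref{ET}) over $|x-E|\le\ell$ against $\chi(x)=(1-(x-E)^2/\ell^2)^2$. In $\int\chi(x)\E\psi'(x+i\eta)dx$, move the contour to the upper half-circle $|\zeta-E|=\ell$, on which $|\chi(\zeta)|=4(\Im\zeta/\ell)^2$. This integral is then seen to be $O_\prec(1/\ell)$. Therefore
\[
\int\chi(x)\,\E\mathcal T(x)\,dx\prec\eta^2/\ell+\ell M^{-1/2}.
\]
On the other hand $\mathcal T\ge0$, and for $|x-E|\le\eta$ we have $\mathcal T(x)\ge\frac1{25}\sum_{|\lambda_j-E|\le\eta}|(Bu_j,u_j)|^2$. Thus
\[
\E\sum_{|\lambda_j-E|\le\eta}|(Bu_j,u_j)|^2\prec\frac\eta\ell+\frac{\ell M^{-1/2}}\eta=2n^{-1/20}.
\]
By the Schwarz inequality and (\ref{count}), these eigenvalues contribute $O_\prec(n^{-1/40})$ to $\E\Xi$. By (\ref{count}) the others contribute $O_\prec(M^{-1})$.
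\end{proof}

We can now derive the loop equations. Given $z_1,\dots,z_k$, with $k\ge0$, put $\Pi=\prod_jg(z_j)$ and $\Pi_j=\prod_{l\ne j}g(z_l)$. From now on $z_j$ denotes these points, and not the characteristic. With $g=g(z)$, define
\begin{multline}\label{Lam}
\Lambda(z;z_1,\dots,z_k)=\E\Big\{\Big((g-f_*)(g-\bar f_*)+\frac{2-\beta}{\beta n}g'\Big)\Pi\\
+\frac2{\beta n^2}\sum_{j=1}^k\av{G(z)G^2(z_j)}\Pi_j\Big\}.
\end{multline}

\begin{proposition}\label{p:loop}
For fixed $k$ and $\varepsilon$ and for large $n$, we have $|\Lambda|\le n^{-1/120+C\varepsilon}$ uniformly in $z,z_1,\dots,z_k\in\mathcal M_\varepsilon$.
\end{proposition}

\begin{proof}
We first integrate by parts in a single vector. Fix $\alpha\in I$, write $Y=Y_\alpha$, $\tau=\tau_\alpha$ and $X=\sqrt nY$, and regard
\[
V(X)=n^{-1/2}\,\Pi\,G(z)Y=d_\alpha(z)\,\Pi\,n^{-1}G_\alpha(z)X
\]
as a function of $X$. Then $(V,X)=q_\alpha(z)\Pi$. The derivative $\partial H/\partial Y_b$ is $\tau(\mathbf e_bY^T+Y\mathbf e_b^T)$ if $\beta=1$ and $\tau\mathbf e_bY^*$ if $\beta=2$, where $\mathbf e_b$ is the coordinate vector. Hence
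\begin{multline}\label{div}
\mathrm{div}\,V=\Big(g-\tau gq_\alpha-\frac{2-\beta}{\beta n}\tau(G^2Y,Y)\Big)\Pi\\
-\frac{2\tau}{\beta n^2}\sum_j(G(z)G^2(z_j)Y,Y)\Pi_j .
\end{multline}
We apply Lemma \ref{l:stein} to the mean $\overline V(X)$ of $V(X)$ over all the \emph{other} vectors. It is this mean that makes the second derivatives small.

Let $\mathcal A$ be the family of matrices $n^{-1}G_\alpha(\zeta)$ and $n^{-2}G_\alpha^2(\zeta)$, where $\zeta$ is one of $z,z_1,\dots,z_k$ or its conjugate. These matrices do not depend on $X$. By (\ref{rank1}),
\[
d_\alpha(\zeta)=(1+\tau(AX,X))^{-1},\qquad g(\zeta)=\Tr A-\tau d_\alpha(\zeta)(A^2X,X),\qquad A=n^{-1}G_\alpha(\zeta).
\]
So $\nabla^2V$ is a sum of boundedly many tensors of the forms
\begin{equation}\label{tens}
h\cdot A_1X\otimes A_2X\otimes A_3X,\qquad h\cdot A_1\otimes A_2X,\qquad A_i\in\mathcal A,
\end{equation}
up to the order of indices. If $\beta=2$ we use Wirtinger derivatives, and some factors are replaced by their complex conjugates. The scalar $h$ is a polynomial in the $d_\alpha(\zeta)$, $\Tr A$ and $(AX,X)$, $A\in\mathcal A$. By Proposition \ref{p:iso} and (\ref{mom}),
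\[
|h|+\Tr|A|+|AX|\prec n^{C\varepsilon},\qquad (Ax,y)\prec n^{-1+C\varepsilon}|x||y|
\]
for $A\in\mathcal A$ and any $x,y$ independent of $A$.

Let a prime indicate an independent copy of the other vectors, with the same $X$. Taking $x=X$ and $y=A'X$, and then expanding $A'$ in its eigenbasis, we get
\[
(AX,A'X)\prec n^{-1/2+C\varepsilon},\qquad \Tr AA'^*\prec n^{-1+C\varepsilon}.
\]
The squared norm of the mean of a tensor is the mean of its scalar product with an independent copy. For both forms in (\ref{tens}) this scalar product is $O_\prec(n^{-3/2+C\varepsilon})$. Hence $\E\|\nabla^2\overline V(X)\|_2^2\prec n^{-3/2+C\varepsilon}$, and Lemma \ref{l:stein} gives
\[
\E\{q_\alpha\Pi-\mathrm{div}\,V\}\prec n^{-1/4+C\varepsilon}.
\]

Insert (\ref{div}), multiply by $\tau_\alpha/n$ and sum over $\alpha\in I$. Let $S_i,\gamma_i,a_i$, $i=1,2$, be the quantities (\ref{Sga}) for $\omega_\alpha=\tau_\alpha^i$, and let $\bar\tau=n^{-1}\sum_I\tau_\alpha$. Then
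\begin{multline}\label{pre}
\E\Big\{\Big(\av{S_1G}+g\av{S_2G}-\bar\tau g+\frac{2-\beta}{\beta n}\av{S_2G^2}\Big)\Pi\\
+\frac2{\beta n^2}\sum_j\av{S_2G(z)G^2(z_j)}\Pi_j\Big\}\prec n^{-1/4+C\varepsilon}.
\end{multline}

It remains to remove $S_1$ and $S_2$. For $B=S_i-\gamma_i$, the spectral theorem and (\ref{comp}) give
\[
n^{-1}|\av{BG^2(z)}|+n^{-2}|\av{BG(z)G^2(z_j)}|\le n^{C\varepsilon}\,\Xi .
\]
With $z'=E+in^{-1+1/60}$, they also give
\[
|\av{BG(z)}-\av{BG(z')}|=|z-z'|\,|\av{BG(z)G(z')}|\le n^{1/60+C\varepsilon}\,\Xi ,
\]
while $\av{BG(z')}=a_i+O_\prec(n^{-1/120})$ by (\ref{BG}). All factors $g$ are $O_\prec(n^{3\varepsilon})$. By Proposition \ref{p:que}, at the cost of $O_\prec(n^{-1/120+C\varepsilon})$ we may replace $\av{S_iG}$ in (\ref{pre}) by $a_i+\gamma_ig$, and $S_2$ in the last two terms by $\gamma_2$.

Finally, the identity
\[
(1+\tau g)(g+\tau|f_*|^2)-g|1+\tau f_*|^2=\tau(g-f_*)(g-\bar f_*)
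\]
shows that $a_1+\gamma_1g+g(a_2+\gamma_2g)-\bar\tau g=\gamma_2(g-f_*)(g-\bar f_*)$. So the left side of (\ref{pre}) becomes $\gamma_2\Lambda$, and $\gamma_2\ge c$ by (A) and (B).
\end{proof}

We come to our second main result.

\begin{theorem}\label{t:bulk}
Let the matrices $H_{n,m}$ and the points $E=E_n$ satisfy (A) and (B) with a fixed $\delta$, and let $\rho=\pi^{-1}\Im f(E+i0)$. Then, as $n\to\infty$, the point process $\{n\rho(\lambda_j-E)\}$ has the sine limit (\ref{sine}), with $\beta=1$ for real and $\beta=2$ for complex vectors.
\end{theorem}

\begin{proof}
Fix $k$ and a small $\varepsilon>0$. Let $W$ be independent of $H$, and put
\[
H(t)=H+\sqrt tW,\qquad 0\le t\le t_*=n^{-1+\varepsilon},\qquad E_*=E-t_*\Re f_* .
\]
Let $G_t,g_t,\Lambda_t$ correspond to $H(t)$, with the same $f_*$ in (\ref{Lam}). Outside an event of exponentially small probability, $\|\sqrt tW\|\le n^{-1/3}$. Conditionally on such a $W$, $H(t)$ is again of the form (\ref{H}), and it satisfies (A) and (B) by Lemma \ref{l:reg}. Hence (\ref{count}) holds for $H(t)$ near $E$, and $|\Lambda_t|\le n^{-1/120+C\varepsilon}$ on $\mathcal M_{2\varepsilon}$.

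Take $z_1,\dots,z_k$ with $|\Im z_j|=n^{-1-\varepsilon}$ and $\Re z_j=E+O(1/n)$. Put $\zeta_j=z_j-t\Re f_*$, and let $g_j,g_j',g_j''$ be the values of $g_t$ and of its $z$-derivatives at $\zeta_j$. Gaussian integration by parts in $W$ gives
\begin{align*}
\frac d{dt}\E\prod_jg_j&=\sum_j\E\Big\{\Big((g_j-\Re f_*)g_j'+\frac{2-\beta}{2\beta n}g_j''\Big)\prod_{l\ne j}g_l\Big\}\\
&\quad+\frac1{\beta n^2}\sum_{j\ne l}\E\Big\{\av{G_t^2(\zeta_j)G_t^2(\zeta_l)}\prod_{i\ne j,l}g_i\Big\}\\
&=\frac12\sum_j\frac\partial{\partial z}\Lambda_t\big(z;(\zeta_l)_{l\ne j}\big)\Big|_{z=\zeta_j}.
\end{align*}
By Cauchy's formula the last expression is $O(n^{1-1/120+C\varepsilon})$. Integrating up to $t_*$ and taking $\varepsilon$ small in terms of $k$, we obtain
\begin{equation}\label{GFC}
\E\prod_jg_{t_*}(z_j-t_*\Re f_*)-\E\prod_jg(z_j)=O(n^{-1/240}).
\end{equation}
The same holds for products of fewer than $k$ factors.

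Let $\varphi\in C_c^\infty(\mathbb R)$. The Poisson integral of $\varphi$ at height $y$ differs from $\varphi(x)$ by $O(y/(1+x^2))$. By (\ref{count}) the statistic $\sum_j\varphi(n\rho(\lambda_j-E))$ is therefore $O_\prec(1)$, and it equals
\[
\frac n\pi\int\varphi(n\rho(x-E))\,\Im g(x+in^{-1-\varepsilon})\,dx+O_\prec(n^{-\varepsilon}).
\]
The same is true for $H(t_*)$ and $E_*$. By (\ref{GFC}), the joint moments of order at most $k$ of these statistics differ by $o(1)$ for the two matrices. For $\varphi=\varphi_1\otimes\dots\otimes\varphi_k$, the left side of (\ref{sine}) is a linear combination of such moments. These functions determine vague convergence. So it suffices to prove that $\{n\rho(\lambda_j(H(t_*))-E_*)\}$ has the sine limit.

Now condition on $H$. With probability at least $1-n^{-k-1}$ we have $\sup|F_N-F|\le n^{-1+\varepsilon/4}$ and $\|H-E\|\le n^C$. The complement of this event contributes $o(1)$ to (\ref{sine}). On this event, (\ref{gf}) and Lemma \ref{l:reg} show that $A=H$ satisfies the hypotheses of Theorem \ref{t:LSY}.

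It remains to compute $\rho'$ at $E'=E_*$. For $|w-f_*|\le\Im f_*/2$ and $0<y\le t_*$, the same estimates give $g(E_*+iy+t_*w)=f_*+o(1)$ uniformly. By Rouch\'e's theorem the equation $w=g(E_*+iy+t_*w)$ has a solution $w=f_*+o(1)$, and by uniqueness it is $s_{t_*}(E_*+iy)$. Hence $\rho'=\rho+o(1)$.

A dilation by $1+o(1)$ does not affect (\ref{sine}). So the sine limit holds conditionally, along every sequence of matrices $H$ from the above events. It is therefore uniform on these events, and averaging over $H$ completes the proof.
\end{proof}

\begin{remark}
Let $H_n^{(0)}=0$, $\tau_\alpha=1$ and $m/n\to c\in(0,\infty)$. Then (A) and (B) hold at every fixed $E\in((1-\sqrt c)^2,(1+\sqrt c)^2)$. Thus the sample covariance matrix of any isotropic log-concave law has the sine limit at every point of its bulk. The Gram matrix $\{(Y_\alpha,Y_{\alpha'})\}$ has the same non-zero eigenvalues, so both theorems apply to it after the obvious change of normalization.
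\end{remark}

\end{document}
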